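\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sm}{\setminus}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\der}{\partial}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Tan}{Tan}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\newtheorem{Pro}[The]{Proposition}

\begin{document}
\title{{\bf Preiss's density theorem in Heisenberg groups\\ for measures of low codimension}}
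\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Preiss's density theorem in the Heisenberg group $\H^n$, equipped with the Kor\'anyi distance, in every codimension $k\leq n$. If the $(2n+2-k)$-dimensional density of a Radon measure exists and is positive and finite almost everywhere, then the measure has a unique flat blow-up at almost every point and is concentrated on countably many $\H$-regular submanifolds. This was known for $k=1$. The proof rests on the intrinsic blow-up of submanifolds at transverse points. Iterating it, we show that the support of an almost flat uniform measure has odd degree over the corresponding vertical subgroup.
\end{abstract}

\tableofcontents

\section{Introduction}

By a theorem of Preiss \cite{Pre}, a Radon measure on Euclidean space is $m$-rectifiable as soon as its $m$-dimensional density exists and is positive and finite almost everywhere. The {\em density problem} in the Heisenberg group $\H^n$ asks whether the same condition detects the rectifiable measures of the sub-Riemannian geometry. Throughout the paper $B_{x,r}$ is the open Kor\'anyi ball, and we say that a Radon measure $\mu$ {\em has $m$-density} if
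\begin{equation}\label{dens}
\Theta(x)=\lim_{r\to0^+}\frac{\mu(B_{x,r})}{r^m}
\quad\mbox{exists in $(0,+\infty)$ for $\mu$-a.e. }x.
\end{equation}
The role of $C^1$ submanifolds is played by the $\H$-regular submanifolds of Franchi, Serapioni and Serra Cassano \cite{FSSC1}, \cite{FSSC2}. Those of codimension $k$ are locally zero sets of $\R^k$-valued mappings with continuous and surjective horizontal differential. They are defined for $1\leq k\leq n$, the so-called low codimensions, and their Hausdorff dimension is $2n+2-k$.

Chousionis and Tyson \cite{CT} showed that (\ref{dens}) forces $m$ to be an integer. Merlo solved the problem in codimension one, proving flatness of the tangent measures in \cite{Mer1} and a Marstrand--Mattila criterion in \cite{Mer2}. Together with \cite{CMT} and \cite{AM2}, this settles the first Heisenberg group. The codimension one case of parabolic space is treated in \cite{MMP}. The extension to higher codimension is proposed in \cite{Mer1} and \cite{Mer2}, and we know of no published solution for any $2\leq k\leq n$. The method of \cite{Mer1} places the support of a uniform measure inside a quadric, which nearly determines the support only when $k=1$. In this paper we solve the problem for all $k\leq n$.

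Our starting point is Magnani's blow-up theorem \cite{Mag}. If $\Sigma$ is a $p$-dimensional $C^1$ submanifold and $T_x\Sigma$ is not horizontal, then the intrinsic dilations of $\Sigma$ at $x$ converge to a vertical subgroup, and
\[
\lim_{r\to0^+}\frac{\vol_p(\Sigma\cap B_{x,r})}{r^{p+1}}=\frac{\alpha}{|\tau_{\Sigma,\cV}(x)|}.
\]
Here $\tau_{\Sigma,\cV}$ is the vertical tangent $p$-vector and $\alpha$ is a constant. Thus regularity produces a flat blow-up and a density. Our first result goes from the density back to the blow-up. We write $\mu_{x,r}(A)=r^{-m}\mu(x\,\delta_rA)$. For a subspace $V\subset\R^{2n}$ of codimension $k$, we denote by $\sigma_V$ the Haar measure of the vertical subgroup $V\times\R$ that gives mass one to the unit ball.

\begin{The}[Blow-up]\label{main1}
Let $1\leq k\leq n$, let $m=2n+2-k$ and let $\mu$ be a Radon measure on $\H^n$ having $m$-density. Then for $\mu$-a.e. $x$ there is a subspace $V(x)\subset\R^{2n}$ of codimension $k$ such that
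\[
\mu_{x,r}\longrightarrow\Theta(x)\,\sigma_{V(x)}\quad\mbox{weakly as }r\to0^+.
\]
\end{The}

Whitney's extension theorem turns this into rectifiability.

\begin{The}[Density theorem]\label{main2}
Under the same assumptions, $\mu$ is absolutely continuous with respect to the spherical Hausdorff measure $\cS^m$, and $\mu$-almost all of $\H^n$ is covered by countably many $\H$-regular submanifolds of codimension $k$.
\end{The}

The converse implication is known, see \cite{MSSC}, \cite{JNV}, \cite{AM1}. Hence (\ref{dens}) characterizes intrinsic rectifiability in all low codimensions. We make no claim for $m\leq n+1$ or for other homogeneous distances.

At almost every point the tangent measures of $\mu$ are multiples of {\em uniform measures}, which give mass $r^m$ to each ball of radius $r$ centered on their support. Preiss and Merlo show that flat measures are disconnected from the other uniform measures. We replace this step with a weaker, topological statement.

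\begin{The}[Intersection theorem]\label{main3}
Let $V\subset\R^{2n}$ have codimension $k$, with $1\leq k\leq n$, and let $L$ be a horizontal subgroup complementary to $V\times\R$. If a $(2n+2-k)$-dimensional uniform measure is sufficiently close to $\sigma_V$ in the weak topology, then its support meets the coset $xL$ for every $x$ in the closed unit ball.
\end{The}

Let us describe the proof. The support of a uniform measure is a real analytic set, hence a cycle modulo two, and we have to show that its degree over $V\times\R$ is odd. The danger is a support spread over a thin tube. We blow up at the radius of the tube, which then becomes a hypersurface with controlled curvature and only transverse points. An averaging argument finds a place on this hypersurface where the measure is almost flat again. We are now in the initial situation, with the same degree and with one more independent equation for the support. After at most $k$ steps the support lies in a single graph.

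To deduce Theorem~\ref{main1}, we choose among the flat tangents at a point one whose projections along horizontal subgroups are largest. By Theorem~\ref{main3}, projections do not shrink when the measure first moves away from this tangent. The existence of the density leaves no spare mass for such a motion.

Several ingredients come from earlier work. Tangent measures, and the quadrics obtained by expanding a radial potential, are due to Preiss \cite{Pre} and were adapted to groups in \cite{Mat2}, \cite{Mer1}. Analyticity of supports comes from \cite{KiP}, \cite{CT}. The area formula of \cite{Mag} and expansions for the mass of small balls were applied to uniform measures in \cite{CMT}, \cite{Mer1}, following \cite{KoP}. The use of large projections goes back to Marstrand \cite{Mar} and Mattila \cite{Mat1}, and Lipschitz stopping scales to David and Semmes \cite{DS}. Lemma~\ref{finite} is a form of an observation of Vittone \cite{Vit}.

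The paper is arranged as follows. Section~\ref{basic} fixes the notation and states the results we take from \cite{Mag}. Section~\ref{unif} applies them to uniform measures. Theorem~\ref{main3} is proved in Section~\ref{almost}, and Theorems~\ref{main1} and~\ref{main2} in Section~\ref{density}.

\section{Notation and basic facts}\label{basic}

We fix $1\leq k\leq n$ and set $p=2n+1-k$ and $m=p+1$, so that $p>n$. The group $\H^n$ is $\R^{2n}\times\R$ with the product
\[
(z,t)(z',t')=(z+z',\,t+t'+\omega(z,z')),\qquad
\omega\big((\xi,\eta),(\xi',\eta')\big)=\lan\xi,\eta'\ran-\lan\eta,\xi'\ran,
\]
and the dilations $\delta_r(z,t)=(rz,r^2t)$. The first component of a point $x$ is denoted by $z(x)$. The Kor\'anyi norm and distance are
\[
\|(z,t)\|=(|z|^4+4t^2)^{1/4},\qquad d(x,y)=\|x^{-1}y\|,
\]
and $B_r=B_{0,r}$. Unitary rotations of $z$ are isometric automorphisms.

For $v\in\R^{2n}$ let $X_v=\der_v+\omega(z,v)\der_t$, and let $Z=\der_t$. These fields are left invariant and $[X_v,X_w]=2\omega(v,w)Z$. The $X_v$ span the horizontal distribution, which is the kernel of the contact form $\theta=dt-\lan\xi,d\eta\ran+\lan\eta,d\xi\ran$. The {\em horizontal differential} of a mapping $f$ is given by $d_Hf(x)v=X_vf(x)$. We use the Riemannian metric that makes $(X_{e_1},\ldots,X_{e_{2n}},Z)$ orthonormal, and $\vol_q$ is its $q$-dimensional surface measure.

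\begin{Def}[Transverse points]{\rm
Let $\Sigma$ be a $q$-dimensional $C^1$ submanifold. A point $x\in\Sigma$ is {\em transverse} if $\theta$ does not vanish on $T_x\Sigma$. Expand a unit tangent $q$-vector of $\Sigma$ in the above frame. The sum of the terms containing $Z$ is the {\em vertical tangent $q$-vector} $\tau_{\Sigma,\cV}(x)$. It is nonzero exactly at transverse points.
}\end{Def}

The next theorem collects Theorems 1.1 and 1.2 of \cite{Mag} for the Kor\'anyi distance. The second formula includes the negligibility of nontransverse points, proved in \cite{Mag5}.

\begin{The}[Magnani]\label{mag}
Let $1\leq q\leq2n$. Let $\alpha_q$ be the Euclidean $q$-dimensional measure of $B_1\cap(E\times\R)$, where $E\subset\R^{2n}$ is any subspace of dimension $q-1$. If $x$ is a transverse point of a $q$-dimensional $C^1$ submanifold $\Sigma$, then
\begin{equation}\label{magblow}
\lim_{r\to0^+}r^{-q-1}\,\vol_q(\Sigma\cap B_{x,r})=\alpha_q/|\tau_{\Sigma,\cV}(x)|.
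\end{equation}
Moreover, there is a constant $c_q>0$ such that for all Borel sets $A\subset\Sigma$
\begin{equation}\label{magarea}
\cS^{q+1}(A)=c_q\int_A|\tau_{\Sigma,\cV}|\,d\vol_q.
\end{equation}
\end{The}

We set $\alpha=\alpha_p$. The reason behind (\ref{magblow}) is that intrinsic dilations reduce the equations of $\Sigma$ to their horizontal differentials. We need this fact for varying equations and up to second order. {\em Smooth convergence} means locally uniform convergence with all derivatives.

\begin{Lem}[Blow-up of equations]\label{taylor}
Let $f_j\to f$ smoothly near $0$, let $x_j\to0$ and let $r_j\to0^+$. Write
\[
f(u)=f(0)+d_Hf(0)z(u)+f^{(2)}(u)+O(\|u\|^3),
\]
where $f^{(2)}$ is a polynomial with $f^{(2)}\circ\delta_r=r^2f^{(2)}$. Then, smoothly in $u\in\H^n$,
\begin{align}
r_j^{-1}\big(f_j(x_j\delta_{r_j}u)-f_j(x_j)\big)&\longrightarrow d_Hf(0)z(u),\label{T1}\\
r_j^{-2}\big(f_j(x_j\delta_{r_j}u)-f_j(x_j)\big)-r_j^{-1}d_Hf_j(x_j)z(u)&\longrightarrow f^{(2)}(u).\label{T2}
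\end{align}
\end{Lem}
{\sc Proof}.
The functions $u\mapsto f_j(x_ju)$ converge smoothly to $f$ near $0$, and their $z$-differential at $0$ is $d_Hf_j(x_j)$. Give weight one to $z$ and weight two to $t$. By Taylor's formula, each of these functions is its Taylor polynomial of weight at most two plus a finite sum of monomials of weight at least three, multiplied by functions whose derivatives are bounded independently of $j$. Composing with $\delta_{r_j}$ gives both limits. $\Box$

\medskip
Let $\cM$ be the space of Radon measures on $\H^n$, with the topology of weak convergence against $C_c(\H^n)$. It is separable and metrizable, and we fix a compatible distance $\bd\leq1$. The map $(\mu,x,r)\mapsto\mu_{x,r}$ is continuous and $(\mu_{x,r})_{u,s}=\mu_{x\delta_ru,rs}$.

\begin{Def}[Uniform measures and flat measures]{\rm
We denote by $\cU$ the set of all $\nu\in\cM$ such that $0\in\spt\nu$ and $\nu(B_{x,r})=r^m$ for all $x\in\spt\nu$ and $r>0$. Let $\cG$ be the Grassmannian of subspaces of $\R^{2n}$ of codimension $k$. For $V\in\cG$ we set $W_V=V\times\R$, and $\sigma_V$ is $\alpha^{-1}$ times the Lebesgue measure of $W_V$. The set of {\em flat measures} is $\cF=\{\sigma_V\mid V\in\cG\}\subset\cU$.
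}\end{Def}

The map $V\mapsto\sigma_V$ is a homeomorphism onto $\cF$. The following facts are immediate from the definition, see also \cite{Mer1}. The set $\cU$ is compact, and it contains $\nu_{x,r}$ whenever $\nu\in\cU$ and $x\in\spt\nu$. If $\nu_j\to\nu$ in $\cU$, then {\em the supports converge}: each point of $\spt\nu$ is a limit of points $x_j\in\spt\nu_j$, and each cluster point of a sequence $x_j\in\spt\nu_j$ lies in $\spt\nu$.

A subspace $L\subset\R^{2n}$ is {\em isotropic} if $\omega$ vanishes on it. We then identify it with the {\em horizontal subgroup} $L\times\{0\}$. Let $\dim L=k$ and let $\pi_L(x)=xL$. If $z_1\in L^\perp$ and $z_2\in L$, the coset of $(z_1+z_2,t)$ meets $L^\perp\times\R$ only at $(z_1,t-\omega(z_1,z_2))$. Thus we may identify $\H^n/L$ with $L^\perp\times\R$, and we let $\lambda_L$ be $\alpha^{-1}$ times its Lebesgue measure. The same formula shows that left translations preserve $\lambda_L$ and that $\delta_r$ multiplies it by $r^m$. In particular,
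\begin{equation}\label{projball}
\lambda_L\big(\pi_L(B_{x,r})\big)=C\,r^m.
\end{equation}
For $V\in\cG$, let $n_V$ and $\xi_L$ be unit $k$-vectors associated with $V^\perp$ and $L$, and set
\[
J_L(V)=|\lan n_V,\xi_L\ran|.
\]
This is the jacobian of the orthogonal projection of $V$ to $L^\perp$, hence also that of $\pi_L$ on $W_V$. It is positive exactly when $\R^{2n}=V\oplus L$. In that case $\pi_L$ maps $W_V$ diffeomorphically onto $\H^n/L$ and
\begin{equation}\label{projflat}
(\pi_L)_\sharp\sigma_V=J_L(V)^{-1}\lambda_L.
\end{equation}

\begin{Lem}\label{finite}
There are isotropic $k$-planes $L_1,\ldots,L_N$ such that the map
$\bJ=(J_{L_1},\ldots,J_{L_N}):\cG\to\R^N$ has finite fibers.
\end{Lem}
{\sc Proof}.
We first recall that a subspace of codimension at most $n$ in a $2n$-dimensional symplectic space has an isotropic complement. In a suitable symplectic basis $(e_i,f_i)$ it is spanned by $e_1,f_1,\ldots,e_a,f_a,e_{a+1},\ldots,e_{a+b}$, with $c=n-a-b\leq a$. An isotropic complement is spanned by $f_{a+1},\ldots,f_{a+b}$ and by the vectors $e_{a+b+i}+e_i$ and $f_{a+b+i}-f_i$, for $1\leq i\leq c$.

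Choose the $L_i$ so that the $\xi_{L_i}$ have the same linear span as the $\xi_L$ of all isotropic $k$-planes. On a fiber of $\bJ$ the vector $(\lan n_V,\xi_{L_i}\ran)_i$ takes finitely many values. Suppose that $V\neq V'$ give the same value. Then $J_L(V)=J_L(V')$ for every isotropic $k$-plane $L$. It suffices to show that $V'$ is the symplectic orthogonal $V^\omega$.

Let $v\in V\sm V'$ and suppose that $V'\not\subset v^\omega$. Then $V'\cap v^\omega$ embeds with codimension $k-1$ in the $(2n-2)$-dimensional symplectic space $v^\omega/\R v$. An isotropic complement of its image lifts to an isotropic $k$-plane $L$ with $v\in L$ and $L\cap V'=\{0\}$. This gives $J_L(V)=0<J_L(V')$, which is impossible. Since $V\sm V'$ spans $V$, we obtain $V'\subset V^\omega$. Equality follows from $\dim V^\omega=k\leq\dim V'$. $\Box$

\section{Uniform measures at transverse points}\label{unif}

The support of any $\nu\in\cU$ is the zero set of a real analytic function on $\R^{2n+1}$, by \cite{CT}. We recall the reason. For $s=1,2,\ldots$ the functions
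\[
h_s(x)=\int e^{-s\,d(x,y)^4}\,d\nu(y)-\Gamma(1+m/4)\,s^{-m/4}
\]
extend to entire functions and vanish on $\spt\nu$. At any other point they are negative for large $s$. So one may take $\sum a_sh_s^2$, with $a_s>0$ decreasing fast enough.

We use two classical properties of such a zero set $S$. First, $S$ has a locally finite partition into analytic submanifolds, called strata, such that the frontier of each stratum is a union of strata of lower dimension, see \cite{BM}. Second, if the largest dimension of a stratum is $p$, then $S$ has a {\em fundamental class modulo two}, by Borel and Haefliger \cite{BH}. This is a class in the Borel--Moore homology group $H_p(S;\mathbb{Z}_2)$ that induces the generator of the local homology at every point of a $p$-dimensional stratum.

\begin{Def}[Regular points]{\rm
Let $\nu\in\cU$. A point $x\in\spt\nu$ is {\em regular} if near $x$ the support is a $p$-dimensional analytic submanifold $\Sigma$ and $x$ is a transverse point of $\Sigma$. We then set
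\[
V_\nu(x)=\{v\in\R^{2n}\mid X_v(x)\in T_x\Sigma\}\in\cG.
\]
}\end{Def}
Regular points form a relatively open subset of the support, on which $V_\nu$ is continuous.

\begin{Pro}\label{struct}
Let $\nu\in\cU$ and $V\in\cG$.
\begin{enumerate}
\item The analytic set $\spt\nu$ has dimension $p$. The set $\Sigma$ of regular points has full measure, and $\nu=\alpha^{-1}|\tau_{\Sigma,\cV}|\,\vol_p$ on $\Sigma$.
\item If $\spt\nu$ contains a nonempty open piece of a coset of $W_V$, or if $\spt\nu\subset W_V$, then $\nu=\sigma_V$.
\item If $x$ is regular, then $\nu_{x,r}\to\sigma_{V_\nu(x)}$ as $r\to0^+$.
\end{enumerate}
\end{Pro}
{\sc Proof}.
The measure $\nu$ is comparable to the restriction of $\cS^m$ to $S=\spt\nu$. In particular, $S$ has empty interior. A stratum of dimension $q>n$ cannot be everywhere horizontal. By (\ref{magarea}) it contains a compact set of positive $\cS^{q+1}$ measure, so $q+1\leq m$. As $p>n$, all strata have dimension at most $p$, and those of dimension $p$ are open in $S$. Again by (\ref{magarea}), the strata of smaller dimension and the nontransverse points of the $p$-dimensional strata are $\cS^m$-negligible. On $\Sigma$, the measure $\alpha^{-1}|\tau_{\Sigma,\cV}|\vol_p$ is absolutely continuous with respect to the doubling measure $\nu$. Its derivative equals one by (\ref{magblow}). This proves 1.

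If $S$ contains an open piece of $xW_V$, it contains the whole coset by analyticity. Almost every point of the coset is regular, and near such a point $S=xW_V$. By 1, the measure $\nu$ dominates the left translate of $\sigma_V$ by $x$. The two measures agree on balls centered at $x$, hence they coincide. Since $0\in S$, we get $\nu=\sigma_V$. If $S\subset W_V$, then $\Sigma$ is a nonempty open piece of $W_V$. This proves 2.

Near a regular point $x$ we can write $S=\{G=0\}$, where $G$ is smooth and $d_HG(x)$ has kernel $V_\nu(x)$. By (\ref{T1}), each limit point of $\nu_{x,r}$ is supported in $W_{V_\nu(x)}$. So 3 follows from 2. $\Box$

\begin{Pro}\label{rigid}
Let $\nu\in\cU$. If $V_\nu$ equals a constant $V$ on a nonempty relatively open set $\Sigma$ of regular points, then $\nu=\sigma_V$.
\end{Pro}
{\sc Proof}.
The fields $X_v$ with $v\in V$ are tangent to $\Sigma$. It suffices to prove that $Z$ is tangent too. Then $\Sigma$ contains an open piece of a coset of $W_V$, and Proposition~\ref{struct} applies. If $V$ is not isotropic, $Z$ is a commutator of tangent fields.

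Suppose that $V$ is isotropic, so that $k=n$. Fix a point of $\Sigma$. After a translation and a unitary rotation, this point is $0$ and $V=\{\eta=0\}$. Near $0$ the set $\Sigma\cap\{\xi=0\}$ is a curve $s\mapsto(0,\eta(s),s)$, and we have to show that $\eta'(0)=0$. Following the fields $X_v$, we parametrize $\Sigma$ near $0$ by
\[
\Psi(\xi,s)=(0,\eta(s),s)\,(\xi,0,0)=\big(\xi,\,\eta(s),\,s-\lan\xi,\eta(s)\ran\big).
\]
Put $y=\lan\xi,\eta'(s)\ran$. We have $\der_{\xi_i}\Psi=X_{e_i}$ and $\theta(\der_s\Psi)=1-2y$. The vertical part of $\der_{\xi_1}\Psi\wedge\cdots\wedge\der_{\xi_n}\Psi\wedge\der_s\Psi$ therefore has norm $1-2y$ near $0$. We replace $s$ with the coordinate $t=s-\lan\xi,\eta(s)\ran$, for which $\der_st=1-y$. Proposition~\ref{struct} gives
\[
\alpha\,d\nu=\frac{1-2y}{1-y}\,d\xi\,dt=\big(1-y-y^2+O(|y|^3)\big)\,d\xi\,dt.
\]
In these coordinates $\Sigma\cap B_r$ is contained in $\{|\xi|^4+4t^2<r^4\}$. On the latter set $s=O(r^2)$, so $y=\lan\xi,\eta'(0)\ran+O(r^3)$. The term linear in $\xi$ has integral zero. For small $r$ we obtain
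\[
r^m=\nu(B_r)\leq r^m\big(1-c\,|\eta'(0)|^2r^2+O(r^3)\big)
\]
with $c>0$. Hence $\eta'(0)=0$. $\Box$

\section{Blow-up of almost flat uniform measures}\label{almost}

In this section we prove Theorem~\ref{main3}. We fix $V\in\cG$, write $W=W_V$ and denote by $z^\perp$ the component of $z$ orthogonal to $V$.

Choose a smooth nonincreasing function $\gamma$ that vanishes on $[1,+\infty)$ and satisfies $m\int_0^1\gamma(r^4)r^{m-1}dr=1$. The {\em potential} of $\nu\in\cU$ is
\[
\Phi_\nu(x)=\int\gamma\big(d(x,y)^4\big)\,d\nu(y)-1.
\]
It vanishes on $\spt\nu$, and $\nu_j\to\nu$ implies $\Phi_{\nu_j}\to\Phi_\nu$ smoothly. For the flat measure, a change of variables gives
\begin{equation}\label{flatpot}
\Phi_{\sigma_V}(z,t)=g(|z^\perp|^2),\qquad
g(s)=\frac1\alpha\int_{V\times\R}\gamma\big((|v|^2+s)^2+4\tau^2\big)\,dv\,d\tau-1.
\end{equation}
We have $g(0)=0$ and $g\leq0$ on $[0,+\infty)$. Since $\dim V\geq1$, the number $c_0=-g'(0)$ is positive.

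\begin{Rem}\label{coeff}{\rm
Let $\nu_j\to\nu$ in $\cU$ and let $P:\R^{2n}\to E$ be a linear projection such that $P(z(\spt\nu))$ spans $E$. Suppose that $b_j\in E$, that $h_j\to h$ locally uniformly with $h$ continuous, and that $\lan b_j,Pz\ran+h_j$ vanishes on $\spt\nu_j\cap B_{A_j}$, where $A_j\to\infty$. Then $b_j$ converges to the unique $b\in E$ such that $\lan b,Pz\ran+h$ vanishes on $\spt\nu$. To see this, choose points of $\spt\nu$ that project to a basis of $E$, approximate them by points of $\spt\nu_j$ and solve the resulting linear system for $b_j$.
}\end{Rem}

We first study the uniform measures that stay at a bounded distance from $W$.

\begin{Pro}\label{slab}
Let $\nu\in\cU$ and suppose that $z^\perp$ is bounded on $\spt\nu$.
\begin{enumerate}
\item Every linear function of $z$ that is bounded on $\spt\nu$ vanishes on $V$.
\item There are points $x_j\in\spt\nu$ such that $\nu_{x_j,1}\to\sigma_V$.
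\end{enumerate}
\end{Pro}
{\sc Proof}.
If $x_j\in\spt\nu$ and $R_j\to\infty$, each limit point of $\nu_{x_j,R_j}$ is supported in $W$. By Proposition~\ref{struct},
\begin{equation}\label{blowdown}
\nu_{x_j,R_j}\longrightarrow\sigma_V.
\end{equation}
The convergence of supports gives 1. It also shows that
\begin{equation}\label{coarse}
d(\cdot,\spt\nu)\mbox{ is bounded on each coset of }W.
\end{equation}
Otherwise there are points $y_j$ of a coset with $R_j=d(y_j,\spt\nu)=d(y_j,x_j)\to\infty$ and $x_j\in\spt\nu$. A cluster point of $\delta_{1/R_j}(x_j^{-1}y_j)$ would lie in $W$ and have distance at least one from $\spt\sigma_V=W$.

Let $\cX(\nu)$ be the closure of $\{\nu_{x,1}\mid x\in\spt\nu\}$. Every $\nu'\in\cX(\nu)$ satisfies the hypothesis of the proposition, and $\cX(\nu')\subset\cX(\nu)$. Let $E(\nu')$ be the linear span of $z(\spt\nu')$. Then $V\subset E(\nu')\subset E(\nu)$. Replacing $\nu$ with an element of $\cX(\nu)$ for which this span has least dimension, we may assume that $E(\nu')=E$ for all $\nu'\in\cX(\nu)$. If $E=V$, then $\nu=\sigma_V$ and 2 holds. We suppose that $E\neq V$ and look for a contradiction.

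Consider the functions
\[
H_R(x)=R^2\Big(R^{-m}\int\gamma\big(d(x,y)^4/R^4\big)\,d\nu(y)-1\Big),
\]
which vanish on $\spt\nu$. Let $x_j\in\spt\nu$ and $R_j\to\infty$. Then $H_{R_j}(x_ju)$ is $R_j^2$ times the potential of $\nu_{x_j,R_j}$ at $\delta_{1/R_j}u$. By (\ref{blowdown}), (\ref{flatpot}) and (\ref{T2}), there are $b_j\in E$ such that
\begin{equation}\label{quadric}
H_{R_j}(x_ju)=\lan b_j,z(u)\ran-c_0|z^\perp(u)|^2+o(1)
\end{equation}
locally uniformly for $u\in E\times\R$.

Take first $x_j=0$. Remark~\ref{coeff} provides $a\in E$ such that
\[
q(u)=2c_0\lan a,z(u)\ran-c_0|z^\perp(u)|^2
\]
vanishes on $\spt\nu$. By 1 we have $a\perp V$. Moreover $a\neq0$, because $E\neq V$.

Now let $x_j\in\spt\nu$ be arbitrary. Since $q(x_j)=0$, the function $q(x_ju)$ also has the form (\ref{quadric}), with no error term. Therefore
\[
H_{R_j}(x_ju)-q(x_ju)=\lan b_j',z(u)\ran+o(1),\qquad b_j'\in E,
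\]
and the left side vanishes on $\spt\nu_{x_j,1}$. Every limit point of $\nu_{x_j,1}$ has span $E$, so $b_j'\to0$ by Remark~\ref{coeff}.

Let $\bar a=(a,0)$. By (\ref{coarse}), any sequence of points of $\bar aW$ can be written as $x_ju_j$, with $x_j\in\spt\nu$ and $u_j$ bounded in $E\times\R$. We conclude that $H_R$ converges uniformly on $\bar aW$, as $R\to\infty$, to $q=c_0|a|^2>0$. Hence there are $R,\beta>0$ such that
\[
R^{-m}\int\gamma\big(d(x,y)^4/R^4\big)\,d\nu(y)\geq1+\beta\qquad\mbox{for all }x\in\bar aW.
\]
We integrate this inequality over $x\in B_{\bar a,T}$ with respect to the left translate of $\sigma_V$ by $\bar a$. For fixed $y$, the integral in $x$ of $R^{-m}\gamma(d(x,y)^4/R^4)$ is at most one, because $g\leq0$ in (\ref{flatpot}). It vanishes unless $y\in B_{\bar a,T+R}$. Thus
\[
(1+\beta)\,T^m\leq\nu(B_{\bar a,T+R})\leq(T+R+|a|)^m,
\]
which is false for large $T$. $\Box$

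\medskip
We now fix an isotropic complement $L$ of $V$. We set $D_r=\{\ell\in L\mid|\ell|\leq r\}$ and $\der D_r=\{\ell\in L\mid|\ell|=r\}$. A pair $(x,r)$ is {\em admissible} for $\nu$ if $x\,\der D_r$ does not meet $\spt\nu$. Admissible pairs form an open set.

\begin{Lem}[Degree]\label{degree}
For $\nu\in\cU$ there is a unique locally constant function $\deg_\nu$ on the admissible pairs, with values in $\mathbb{Z}_2$, such that
\[
\deg_\nu(x,r)\equiv\#(xD_r\cap\spt\nu)\pmod2
\]
whenever the coset $xL$ lies outside a fixed $\lambda_L$-negligible set. If $\deg_\nu(x,r)=1$, then $xD_r$ meets $\spt\nu$.
\end{Lem}
{\sc Proof}.
Let $S=\spt\nu$. Call a coset {\em generic} if it meets $S$ only at points of $p$-dimensional strata where the restriction of $\pi_L$ to $S$ is a local diffeomorphism. By Sard's theorem, almost every coset is generic.

Let $(x,r)$ be admissible. The map $(w,\ell)\mapsto wx\ell$ is a diffeomorphism of $W\times L$ onto $\H^n$. Choose a connected open neighbourhood $U$ of $0$ in $W$ such that $Ux\,\der D_r$ misses $S$. Then $S'=S\cap UxD_r$ is open in $S$, and its projection to $U$ is proper. The projection sends the fundamental class of $S'$ to an element of the Borel--Moore group $H_p(U;\mathbb{Z}_2)=\mathbb{Z}_2$. Localizing at $w\in U$ with $wxL$ generic, we see that this element is the parity of $\#(wxD_r\cap S)$. We define $\deg_\nu(x,r)$ to be this element.

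If $(x',r')$ is close to $(x,r)$ and $x'L=wxL$, then $x'D_{r'}\cap S=wxD_r\cap S$. So $\deg_\nu$ is locally constant. Uniqueness and the last claim follow because generic cosets are dense and $S$ is closed. $\Box$

\begin{Rem}\label{homot}{\rm
By uniqueness, $\deg_{\nu_{y,s}}(x,r)=\deg_\nu(y\delta_sx,sr)$. Suppose that $\nu_j\to\nu$ in $\cU$ and that $C$ is a compact connected set of pairs admissible for $\nu$. By the convergence of supports, $\deg_{\nu_j}$ is defined and constant on a fixed neighbourhood of $C$ for all large $j$. In particular, if $\nu_j\to\sigma_V$, $x_j\to0$ and $r>0$, then $\deg_{\nu_j}(x_j,r)=\deg_{\nu_j}(0,1)$ for large $j$.
}\end{Rem}

\begin{The}\label{odd}
If $\nu_j\in\cU$ and $\nu_j\to\sigma_V$, then $\deg_{\nu_j}(0,1)=1$ for all large $j$.
\end{The}
{\sc Proof}.
Call a sequence in $\cU$ {\em even} if $\nu_j\to\sigma_V$ and $\deg_{\nu_j}(0,1)=0$ for all $j$. We say that an even sequence has {\em order} $l\geq0$ if, in a fixed neighbourhood of $0$, there are smooth $\R^l$-valued mappings $G_j$ that vanish on $\spt\nu_j$ and converge smoothly to a mapping $G$ with $d_HG(0)$ surjective. In this case $G$ vanishes on $W$ near $0$. So $d_HG(0)$ vanishes on $V$, its restriction to $L$ is surjective, and $l\leq k$.

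Every even sequence has order $0$. We show that order $k$ is impossible, and that a sequence of order $l<k$ produces one of order $l+1$. It follows that there are no even sequences. We pass to subsequences freely.

\smallskip
{\em Step 1: order $k$ is impossible.}
If $l=k$, then $d_HG(0)$ is invertible on $L$. There is $r>0$ such that $G_j$ is injective on $xD_r$ for all $x$ near $0$ and all large $j$. Each of these discs meets $\spt\nu_j$ at most once. There are regular points of $\nu_j$ arbitrarily close to $0$. Near such a point, $\pi_L$ is injective on the $p$-dimensional manifold $\spt\nu_j$, so its image is open. Hence we find $x_j\in\spt\nu_j$ with $x_j\to0$ and $x_jL$ generic. Then $\deg_{\nu_j}(x_j,r)=1$, contrary to Remark~\ref{homot}.

\smallskip
{\em Step 2: the axis of the tube.}
Let $(\nu_j)$ have order $l<k$. Let $L'$ be the kernel of $d_HG(0)$ in $L$, and let $L=L'\oplus L''$. We write $z=v+z'+z''$ according to $\R^{2n}=V\oplus L'\oplus L''$.

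By the implicit function theorem, for $u$ near $0$ and large $j$ there is a unique small $\ell_j(u)\in L''$ with $G_j(u\,\ell_j(u))=0$. The maps $\ell_j$ converge smoothly to a map $\ell$ that vanishes on $W$ and satisfies $\ell(u)=-z''(u)+O(\|u\|^2)$. We define
\[
f_j(u)=\Phi_{\nu_j}\big(u\,\ell_j(u)\big).
\]
Near $0$, the function $f_j$ vanishes on $\spt\nu_j$. It is locally constant along the cosets of the subgroup $L''$, so $X_ef_j=0$ for $e\in L''$. By (\ref{flatpot}), the $f_j$ converge smoothly to a function $f$ whose differential vanishes on $W$, and
\begin{equation}\label{fexp}
f(u)=-Q(z'(u))+O(\|u\|^3),\qquad Q(z')=c_0|(z')^\perp|^2.
\end{equation}
The quadratic form $Q$ is positive definite on $L'$.

Define $K_j(u)\in L'$ by $\lan K_j(u),e\ran=X_ef_j(u)$ for $e\in L'$, and set $Y_j=(G_j,K_j)$. These mappings take values in a $k$-dimensional space. They converge smoothly to a mapping $Y=(G,K)$ that vanishes on $W$. By (\ref{fexp}) we have $d_HK(0)z=-\nabla Q(z')$, so the kernel of $d_HY(0)$ is exactly $V$. The zero set of $Y_j$ is the axis of the tube, and on $\spt\nu_j$ we have $|Y_j|=|K_j|$.

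By Step 1, no subsequence of $(Y_j)$ vanishes on $\spt\nu_j$ in a fixed neighbourhood of $0$. Hence there are $y_j\in\spt\nu_j$ with $y_j\to0$ and $Y_j(y_j)\neq0$.

\smallskip
{\em Step 3: choice of the point and of the scale.}
Fix a small closed ball $B$ centered at $0$, and let $\ep_j^2$ be the maximum of $|Y_j|$ on $B\cap\spt\nu_j$. Then $\ep_j\to0$. As in Ekeland's principle \cite{Eke}, let $x_j$ maximize $|Y_j(x)|-\ep_jd(x,y_j)$ on $B\cap\spt\nu_j$, and put $\rho_j=|Y_j(x_j)|$. Then $0<\rho_j\leq\ep_j^2$ and $d(x_j,y_j)\leq\ep_j$. Moreover,
\begin{equation}\label{ekel}
|Y_j(x)|\leq\rho_j+\ep_j\,d(x,x_j)\qquad\mbox{for all }x\in B\cap\spt\nu_j.
\end{equation}
Since $d_HY(0)$ is invertible on $L$, there are $c,r_1>0$ such that $|Y_j(x_je)|\geq c|e|-\rho_j$ for all $e\in D_{r_1}$ and large $j$. If also $x_je\in\spt\nu_j$ and $\ep_j\leq c/2$, then (\ref{ekel}) gives $|e|\leq4\rho_j/c$. So the pairs $(x_j,r)$ with $4\rho_j/c<r\leq r_1$ are admissible for $\nu_j$.

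Set $\hat\nu_j=(\nu_j)_{x_j,\rho_j}$. For every fixed $A>4/c$ and large $j$, we obtain
\begin{equation}\label{degzero}
\deg_{\hat\nu_j}(0,A)=\deg_{\nu_j}(x_j,A\rho_j)=\deg_{\nu_j}(x_j,r_1)=0.
\end{equation}

\smallskip
{\em Step 4: blow-up of the tube.}
We may assume that $\hat\nu_j\to\hat\nu\in\cU$ and that $K_j(x_j)/\rho_j$ converges to a unit vector $e_0\in L'$. By (\ref{T1}) and (\ref{ekel}),
\[
|(0,e_0)+d_HY(0)z|\leq1\qquad\mbox{on }\spt\hat\nu.
\]
Thus $z'+z''$ is bounded on $\spt\hat\nu$, and Proposition~\ref{slab} applies to $\hat\nu$.

The mappings
\[
\hat G_j(u)=\rho_j^{-1}G_j(x_j\delta_{\rho_j}u),\qquad
\hat f_j(u)=\rho_j^{-2}f_j(x_j\delta_{\rho_j}u)
\]
are defined on balls exhausting $\H^n$ and vanish there on $\spt\hat\nu_j$. By (\ref{T1}), $\hat G_j$ converges smoothly to $\hat G=d_HG(0)z''$. By (\ref{T2}) and (\ref{fexp}), there are $b_j\in V$ such that
\[
\hat f_j-\lan b_j,v\ran\longrightarrow\hat f(z')=\lan e_0,z'\ran-Q(z')\qquad\mbox{smoothly}.
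\]
By the first part of Proposition~\ref{slab}, the components $v$ of the points of $\spt\hat\nu$ span $V$. Remark~\ref{coeff} then gives $b_j\to b$, with $\lan b,v\ran=-\hat f(z')$ on $\spt\hat\nu$. The right side is bounded there, so $b=0$. Hence $\hat f_j\to\hat f$ smoothly.

Since $e_0\neq0$, the only critical point of $\hat f$ on $L'$ is its maximum point, where $\hat f>0$. Therefore
\begin{equation}\label{nondeg}
\nabla\hat f(\zeta)\neq0\qquad\mbox{whenever $\zeta\in L'$ and }\hat f(\zeta)=0.
\end{equation}

\smallskip
{\em Step 5: a sequence of order $l+1$.}
The second part of Proposition~\ref{slab} gives points $u_i\in\spt\hat\nu$ with $\hat\nu_{u_i,1}\to\sigma_V$. We have $z''(u_i)=0$, and we may assume that $z'(u_i)\to\zeta$, with $\hat f(\zeta)=0$. The left translates of $(\hat G,\hat f)$ by $u_i$ converge smoothly to
\begin{equation}\label{newG}
u\longmapsto\big(d_HG(0)z''(u),\ \hat f(\zeta+z'(u))\big)\in\R^{l+1}.
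\end{equation}
By (\ref{nondeg}), the horizontal differential of this mapping at $0$ is surjective.

Fix $A>4/c$ larger than twice the supremum of $|z'+z''|$ on $\spt\hat\nu$. If $u$ lies on the Euclidean segment from $0$ to $u_i$, then $(u,A)$ is admissible for $\hat\nu$. Choose $u_{ij}\in\spt\hat\nu_j$ with $u_{ij}\to u_i$ as $j\to\infty$. For fixed $i$ and large $j$, Remark~\ref{homot} and (\ref{degzero}) give $\deg_{\hat\nu_j}(u_{ij},A)=0$.

Now let $j=j(i)$ grow fast enough, and put $\nu_i'=(\hat\nu_j)_{u_{ij},1}$. Then $\nu_i'\to\sigma_V$ and $\deg_{\nu_i'}(0,A)=0$. By Remark~\ref{homot}, $\deg_{\nu_i'}(0,1)=0$ for large $i$. The mappings $u\mapsto(\hat G_j,\hat f_j)(u_{ij}u)$ vanish on $B_1\cap\spt\nu_i'$ and converge smoothly to (\ref{newG}). So $(\nu_i')$ is an even sequence of order $l+1$. $\Box$

\medskip
\noindent{\em Proof of Theorem~\ref{main3}}.
Choose $A>1$ so large that $x\,\der D_A$ misses $W$ whenever $\|x\|\leq1$. Let $\nu_j\to\sigma_V$ in $\cU$. By Remark~\ref{homot} and Theorem~\ref{odd}, for large $j$ we have $\deg_{\nu_j}(x,A)=1$ for all $\|x\|\leq1$. By Lemma~\ref{degree}, all these cosets $xL$ meet $\spt\nu_j$. As the sequence was arbitrary, the theorem follows. $\Box$

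\section{Density theorem}\label{density}

Let $\mu$ have $m$-density, and let $\Tan(x)$ be the set of limit points of $\mu_{x,r}$ as $r\to0^+$. If $\Theta(x)$ is finite, the family $\{\mu_{x,r}\}_{r\leq1}$ is relatively compact, so $\Tan(x)$ is compact and nonempty. Since $\mu$ is asymptotically doubling at almost every point, the Lebesgue density theorem holds for $\mu$, see 2.8.17 and 2.9.11 of \cite{Fed}.

\begin{Lem}\label{goodset}
Up to a $\mu$-negligible set, $\H^n$ is covered by countably many compact sets $F$ on which (\ref{dens}) holds and which have the following properties.
\begin{enumerate}
\item There are $C,r_0>0$ such that $C^{-1}r^m\leq\mu(B_{x,r})\leq Cr^m$ for all $x\in F$ and $r\leq r_0$.
\item If $x_j\in F$, $x_j\to x$ and $r_j\to0^+$, then each limit point of $\mu_{x_j,r_j}$ belongs to $\Tan(x)$.
\item If $x\in F$ and an open subset of $\cM$ meets $\Tan(x)$, then it meets $\Tan(y)$ for all $y\in F$ near $x$.
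\end{enumerate}
\end{Lem}
{\sc Proof}.
Let $(\zeta_i)$ be dense in $\cM$. As $h\to\infty$, the Borel functions $x\mapsto\inf_{r<1/h}\bd(\mu_{x,r},\zeta_i)$ converge almost everywhere to $g_i(x)=\bd(\Tan(x),\zeta_i)$. By the theorems of Egorov and Lusin, we may choose the sets $F$ so that 1 holds and, for each $i$, this convergence is uniform on $F$ and $g_i$ is continuous on $F$. Property 3 follows from the continuity of the $g_i$. A limit point $\nu$ as in 2 satisfies $g_i(x)\leq\bd(\nu,\zeta_i)$. Hence $\bd(\nu,\Tan(x))\leq2\,\bd(\nu,\zeta_i)$ for all $i$, and $\nu\in\Tan(x)$. $\Box$

\medskip
\noindent{\em Proof of Theorem~\ref{main1}}.
Fix $F$ as in Lemma~\ref{goodset}, and fix $x_0\in F$ such that $\mu(B_{x_0,r}\sm F)=o(r^m)$. Multiplying $\mu$ by a constant, we may assume that $\Theta(x_0)=1$. We must show that $\cT=\Tan(x_0)$ consists of a single flat measure. All the measures $\mu_{x,r}$ with $x\in F$ and $r\leq1$ lie in a compact subset of $\cM$. So the bounded sequences of measures on $\cM$ constructed below have convergent subsequences, and we pass to these without comment.

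\smallskip
{\em Step 1: an extremal tangent.}
Let $\nu=\lim\mu_{x_0,r_j}$. Then $\nu(B_r)=r^m$ for all $r$. If $u\in\spt\nu$, the choice of $x_0$ provides $x_j\in F$ with $\delta_{1/r_j}(x_0^{-1}x_j)\to u$. So $\nu_{u,s}=\lim\mu_{x_j,sr_j}\in\cT$ for every $s>0$. It follows that $\cT\subset\cU$. By Proposition~\ref{struct}, it also follows that $\cT$ contains a flat measure.

Let $\bJ$ be as in Lemma~\ref{finite}. Among all $V$ with $\sigma_V\in\cT$, choose $V_0$ that maximizes $|\bJ(V)|$. We write $\sigma_0=\sigma_{V_0}$ and $W_0=W_{V_0}$. The set
\[
\cF_0=\{\sigma_V\mid\bJ(V)=\bJ(V_0)\}
\]
is finite. Let $\mathcal{L}$ be the family of those $L_i$ for which $J_{L_i}(V_0)>0$.

Suppose by contradiction that $\cT\neq\{\sigma_0\}$. We fix $\ep>0$ so small that:
\begin{itemize}
\item[(a)] some element of $\cT$ has distance greater than $\ep$ from $\sigma_0$;
\item[(b)] all the elements of $\cF_0\sm\{\sigma_0\}$ have distance greater than $\ep$ from $\sigma_0$;
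\item[(c)] if $\nu\in\cU$ and $\bd(\nu,\sigma_0)\leq\ep$, then $\spt\nu$ meets $xL$ for all $\|x\|\leq1$ and $L\in\mathcal{L}$.
\end{itemize}
The last condition is provided by Theorem~\ref{main3}.

\smallskip
{\em Step 2: the stopping scale.}
Choose $R_j\to0$ such that $\mu^j=\mu_{x_0,R_j}\to\sigma_0$, and set $F_j=\delta_{1/R_j}(x_0^{-1}F)\cap\overline B_3$. Then $\mu^j(B_3\sm F_j)\to0$. For large $j$, the number $\mu^j(B_{x,r})$ is comparable to $r^m$ for $x\in F_j$ and $r\leq5$. By Lemma~\ref{goodset}, all limit points of $\mu^j_{x_j,r_j}$, with $x_j\in F_j$ and $r_j\leq1$, belong to $\cT$.

For $x\in F_j$ we define
\[
s_j(x)=\max\{r\in(0,1]\mid\bd(\mu^j_{x,r},\sigma_0)\geq\ep\}.
\]
By (a) and property 3 of Lemma~\ref{goodset}, this is well defined and positive for large $j$. It is upper semicontinuous in $x$. Every cluster point of a sequence $x_j\in F_j$ lies in $W_0$, by the lower bound on balls. So $\mu^j_{x_j,r_j}\to\sigma_0$ if the radii $r_j\leq1$ stay away from zero. Hence $\max s_j\to0$.

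Next we set
\[
r_j(x)=\max_{y\in F_j}\big(s_j(y)-d(x,y)\big),\qquad x\in F_j.
\]
This function is $1$-Lipschitz, and $0<s_j\leq r_j\leq\max s_j$. In particular,
\begin{equation}\label{above}
\bd(\mu^j_{x,r},\sigma_0)\leq\ep\qquad\mbox{for }x\in F_j\mbox{ and }r_j(x)\leq r\leq1.
\end{equation}
For $0<\kappa<1$, let $\Pi_j^\kappa$ be the image of the restriction of $\mu^j$ to $F_j\cap B_1$ under the map
\[
x\longmapsto\mu^j_{x,\kappa r_j(x)}\in\cM.
\]
Its total mass tends to one as $j\to\infty$.

\smallskip
{\em Step 3: the measure below the stopping scale.}
Let $\beta=\bd(\cdot,\cF)$ and $\beta_0=\bd(\cdot,\cF_0)$. We claim that
\begin{equation}\label{below}
\lim_{\kappa\to0}\limsup_{j\to\infty}\int\beta\,d\Pi^\kappa_j=0,\qquad
\liminf_{\kappa\to0}\liminf_{j\to\infty}\int\beta_0\,d\Pi_j^\kappa>0.
\end{equation}
Fix continuous functions with ${\bf1}_{B_{1/4}}\leq\psi\leq{\bf1}_{B_{1/2}}\leq\ph\leq{\bf1}_{B_1}$, and define
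\begin{align*}
I^+_\kappa(\nu)&=\int\ph(u)\max_{1/2\leq a\leq3/2}\beta(\nu_{u,a\kappa})\,d\nu(u),\\
I^-_\kappa(\nu)&=\int\psi(u)\min_{1/2\leq a\leq3/2}\beta_0(\nu_{u,a\kappa})\,d\nu(u).
\end{align*}
These functions are continuous on $\cM$ and bounded by one on $\cU$. For $\nu\in\cU$, Proposition~\ref{struct} gives, as $\kappa\to0$,
\[
I_\kappa^+(\nu)\longrightarrow0,\qquad
I^-_\kappa(\nu)\longrightarrow\int\psi(u)\,\beta_0(\sigma_{V_\nu(u)})\,d\nu(u).
\]
If the last integral vanishes, then $V_\nu$ takes finitely many values on the regular points of $B_{1/4}$. It is then locally constant there, and Proposition~\ref{rigid} gives $\nu\in\cF_0$. So the second limit is positive on $\cU\sm\cF_0$. Note also that $r_j(x)/r_j(y)\in[1/2,3/2]$ whenever $x,y\in F_j$ and $d(x,y)\leq r_j(y)/2$.

For the first claim, choose $y_i\in F_j\cap B_1$, with $\rho_i=r_j(y_i)$, such that the balls $B_{y_i,\rho_i/10}$ are disjoint and the balls $B_{y_i,\rho_i/2}$ cover $F_j\cap B_1$. Let $P_j$ be the measure on $\cM$ that gives weight $\rho_i^m$ to each $\mu^j_{y_i,\rho_i}$. Its mass is bounded, and
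\[
\int\beta\,d\Pi_j^\kappa\leq\int I_\kappa^+\,dP_j.
\]
The $P_j$ do not depend on $\kappa$, and they converge to a measure supported in $\cT$. We let $j\to\infty$ and then $\kappa\to0$, using dominated convergence.

For the second claim, let $x\in F_j\cap B_{1/2}$ and let $y$ realize the maximum defining $r_j(x)$. Then $d(x,y)<s_j(y)$ and $r_j(y)\leq r_j(x)+d(x,y)=s_j(y)$. So $F_j\cap B_{1/2}$ is covered by balls $B_{y,\rho}$ with $\rho=r_j(y)=s_j(y)$. For large $j$ they lie in $B_1$ and satisfy $\bd(\mu^j_{y,\rho},\sigma_0)=\ep$. By the $5r$-covering theorem we select disjoint balls $B_{y_i,\rho_i}$ among them, with $\sum\rho_i^m$ bounded above and below by positive constants. Let $P_j'$ give weight $\rho_i^m$ to each $\mu^j_{y_i,\rho_i}$. Then
\[
\int I^-_\kappa\,dP_j'\leq\int\beta_0\,d\Pi_j^\kappa+\mu^j(B_1\sm F_j).
\]
The $P_j'$ converge to a nonzero measure supported in $\{\nu\in\cT\mid\bd(\nu,\sigma_0)=\ep\}$. By (b), this set does not meet $\cF_0$. We let $j\to\infty$ and then $\kappa\to0$, and (\ref{below}) is proved.

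\smallskip
{\em Step 4: cosets pass close to $F_j$.}
Put $\eta_j=\mu^j(B_3\sm F_j)^{1/2}+1/j$. A {\em hole} is a ball $B_{x,r}$ with $x\in F_j\cap B_2$, $r\leq1$ and $\mu^j(B_{x,r}\sm F_j)>\eta_jr^m$. Let $O_j$ be the union of all holes. The $5r$-covering theorem and (\ref{projball}) give
\begin{equation}\label{holes}
\lambda_L\big(\pi_L(O_j)\big)\leq C\eta_j\longrightarrow0\qquad\mbox{for }L\in\mathcal{L}.
\end{equation}
We claim that there are $\ep_j\to0$ with the following property. If $L\in\mathcal{L}$, $w\in W_0\cap B_1$ and $wL\cap O_j=\emptyset$, then some $x\in F_j$ satisfies
\begin{equation}\label{close}
d(x,w)\leq\ep_j,\qquad d(x,wL)\leq\ep_j\,r_j(x).
\end{equation}

It suffices to consider a fixed $L$ and an arbitrary sequence of such cosets $\Lambda_j=w_jL$. The restriction of $\mu^j$ to $F_j$ converges to $\sigma_0$ in $B_3$. So $d(w_j,F_j)\leq t_j^2$ for some positive $t_j\to0$. Let $x_j$ minimize $d(x,\Lambda_j)+t_jd(x,w_j)$ on $F_j$, and put $a_j=d(x_j,\Lambda_j)$. Then $d(x_j,w_j)\to0$, $a_j\to0$ and
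\begin{equation}\label{ekel2}
d(y,\Lambda_j)\geq a_j-t_j\,d(x_j,y)\qquad\mbox{for all }y\in F_j.
\end{equation}
Let $\rho_j=\max\{a_j,r_j(x_j)\}$. Along a subsequence $\mu^j_{x_j,\rho_j}\to\nu\in\cT$, and $\bd(\nu,\sigma_0)\leq\ep$ by (\ref{above}). We may also write $\delta_{1/\rho_j}(x_j^{-1}\Lambda_j)=q_jL$, with $\|q_j\|\leq1$ and $q_j\to q$. By (c) there is a point $u\in qL\cap\spt\nu$.

For fixed $A>1$, the balls $B_{x_j,A\rho_j}$ meet $\Lambda_j$, so they are not holes. Hence the rescaled restrictions of $\mu^j$ to $F_j$ also converge to $\nu$. We thus find $u_j\to u$ with $y_j=x_j\delta_{\rho_j}u_j\in F_j$. Since $d(y_j,\Lambda_j)/\rho_j=d(u_j,q_jL)\to0$, inequality (\ref{ekel2}) gives $a_j/\rho_j\to0$. This means that $a_j/r_j(x_j)\to0$, and the claim follows.

By (\ref{below}), we can now choose $\kappa_j\to0$ so slowly that $\ep_j/\kappa_j\to0$ and that $\Pi_j=\Pi_j^{\kappa_j}$ converges, along a subsequence, to a probability measure $\Pi$ on $\cT$ with
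\begin{equation}\label{Pi}
\int\beta\,d\Pi=0,\qquad\int\beta_0\,d\Pi>0.
\end{equation}
In particular, $\Pi$ is concentrated on $\cT\cap\cF$.

\smallskip
{\em Step 5: projections do not decrease.}
We prove that for every $L\in\mathcal{L}$
\begin{equation}\label{projineq}
J_L(V_0)\leq\int J_L(V)\,d\Pi(\sigma_V).
\end{equation}
Choose a continuous function $\chi\geq0$ with compact support in $[0,+\infty)$, such that $\chi(0)>0$ and $\int\chi(d(0,\Lambda))\,d\lambda_L(\Lambda)=1$. By the invariance and homogeneity of $\lambda_L$,
\begin{equation}\label{chi1}
\int s^{-m}\chi\big(d(x,\Lambda)/s\big)\,d\lambda_L(\Lambda)=1\qquad\mbox{for all }x\mbox{ and all }s>0.
\end{equation}
We have $d(u,L)=d(0,u^{-1}L)$, and $\sigma_V$ is invariant under inversion. So (\ref{projflat}) gives
\begin{equation}\label{chi2}
\int\chi(d(u,L))\,d\sigma_V(u)=1/J_L(V).
\end{equation}
If $J_L(V)=0$, this remains true with the value $+\infty$, because both the integrand and the measure are invariant under left translations by $V\cap L\neq\{0\}$.

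Extend $\sigma_V\mapsto J_L(V)$ to a continuous function $\tilde J:\cM\to[0,1]$. Fix $\vartheta>0$, and for $M>0$ set
\[
\Psi=\tilde J+\vartheta+M\beta,\qquad
I_M(\nu)=\int\Psi(\nu_{u,1})\,\chi(d(u,L))\,d\nu(u).
\]
The function $I_M$ is lower semicontinuous on $\cU$ and nondecreasing in $M$. It exceeds one on $\cF$, by (\ref{chi2}). If $\nu\in\cU\sm\cF$, then $\beta(\nu_{u,1})>0$ for $u$ near $0$, so $I_M(\nu)\to\infty$ as $M\to\infty$. Since $\cU$ is compact, we can fix $M$ such that $I_M>1$ on all of $\cU$.

Write $\varrho_j=\kappa_jr_j$ and define on $\H^n/L$ the counting function
\[
N_j(\Lambda)=\int_{F_j\cap B_1}\Psi\big(\mu^j_{x,\varrho_j(x)}\big)\,\varrho_j(x)^{-m}\,
\chi\Big(\frac{d(x,\Lambda)}{\varrho_j(x)}\Big)\,d\mu^j(x).
\]
By (\ref{chi1}) we have $\int N_j\,d\lambda_L=\int\Psi\,d\Pi_j$.

Fix $w\in W_0\cap B_1$, let $\Lambda=wL$, and consider any subsequence along which $\Lambda\cap O_j=\emptyset$. Take $x_j$ as in (\ref{close}) and put $\rho_j=\varrho_j(x_j)$. Then $x_j\to w$ and $d(x_j,\Lambda)/\rho_j\to0$. We may assume that $\mu^j_{x_j,\rho_j}\to\nu\in\cU$. As in Step 4, the balls $B_{x_j,A\rho_j}$ are not holes, and for large $j$ they lie in $B_1$. So the rescaled restrictions of $\mu^j$ to $F_j\cap B_1$ also converge to $\nu$. On $F_j\cap B_{x_j,A\rho_j}$ we have $|\varrho_j/\rho_j-1|\leq A\kappa_j$. We substitute $x=x_j\delta_{\rho_j}u$ in the integral defining $N_j$. For bounded $u$, the resulting integrand is uniformly close to $\Psi(\nu_{u,1})\chi(d(u,L))$ when $j$ is large. Since it is nonnegative, $\liminf N_j(\Lambda)\geq I_M(\nu)>1$.

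We have shown that $\liminf_j\big(N_j+{\bf1}_{\pi_L(O_j)}\big)\geq1$ on $\pi_L(W_0\cap B_1)$. By (\ref{projflat}), this set has measure $J_L(V_0)$. Fatou's lemma, (\ref{holes}) and (\ref{Pi}) now give
\[
J_L(V_0)\leq\int\Psi\,d\Pi=\int J_L(V)\,d\Pi(\sigma_V)+\vartheta.
\]
Letting $\vartheta\to0$ proves (\ref{projineq}).

\smallskip
{\em Step 6: conclusion.}
Inequality (\ref{projineq}) is trivial for the planes $L_i\notin\mathcal{L}$. Multiplying by $J_{L_i}(V_0)$ and summing over $i$, we get
\[
\int\lan\bJ(V),\bJ(V_0)\ran\,d\Pi\geq|\bJ(V_0)|^2.
\]
By the choice of $V_0$, we have $|\bJ(V)|\leq|\bJ(V_0)|$ for $\Pi$-a.e. $\sigma_V$. Hence
\[
\int|\bJ(V)-\bJ(V_0)|^2\,d\Pi\leq0.
\]
Thus $\Pi$ is concentrated on $\cF_0$, contrary to (\ref{Pi}). We conclude that $\cT=\{\sigma_0\}$. $\Box$

\medskip
For the last proof we use the Whitney extension theorem of \cite{FSSC1}, in the following special case. Let $K\subset\H^n$ be compact, let $a:K\to\R^{2n}$ be continuous, and suppose that $\lan a(x),z(x^{-1}y)\ran=o(d(x,y))$ uniformly for $x,y\in K$. Then there is a continuous function $f$ on $\H^n$, with continuous horizontal differential, such that $f=0$ and $d_Hf=\lan a,\cdot\ran$ on $K$.

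\medskip
\noindent{\em Proof of Theorem~\ref{main2}}.
Absolute continuity follows from property 1 of Lemma~\ref{goodset}. By inner regularity, we may assume that the conclusion of Theorem~\ref{main1} holds at every point of each set $F$ of that lemma. Property 3 then shows that $x\mapsto V(x)$ is continuous on $F$.

Let $x_j\neq y_j$ be points of $F$ converging to $x$, and put $r_j=d(x_j,y_j)$. By property 2, $\mu_{x_j,r_j}\to\Theta(x)\sigma_{V(x)}$. By property 1, every cluster point of $\delta_{1/r_j}(x_j^{-1}y_j)$ lies in the support $W_{V(x)}$ of this limit. Since $F$ is compact, it follows that
\[
\mathrm{dist}\big(z(x^{-1}y),V(x)\big)=o\big(d(x,y)\big)\qquad\mbox{uniformly for }x,y\in F.
\]
Cover $F$ by finitely many compact subsets $K$ on which $V(x)^\perp$ has a continuous orthonormal basis $a_1(x),\ldots,a_k(x)$. Applying the extension theorem to each $a_i$, we obtain $f:\H^n\to\R^k$ with continuous horizontal differential, such that $f=0$ and $d_Hf$ is surjective on $K$. Hence $K$ is contained in the $\H$-regular submanifold $\{x\mid f(x)=0,\ d_Hf(x)\mbox{ is surjective}\}$. $\Box$

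\begin{Rem}{\rm
Let $E$ be a Borel set with $\cS^m(E)<\infty$, where $n+2\leq m\leq2n+1$. The upper density of $\cS^m$ restricted to $E$ is positive and finite at almost every point of $E$, see 2.10.18 and 2.10.19 of \cite{Fed}. So the mere existence of $\lim_{r\to0^+}r^{-m}\cS^m(E\cap B_{x,r})$ at almost every $x\in E$ implies that almost all of $E$ is covered by countably many $\H$-regular submanifolds.
}\end{Rem}

\end{document}
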